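\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\tr}{Trace}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[On the Kadison-Kaplansky Conjecture]{On the Kadison-Kaplansky Conjecture:\\ Integrality of the Trace for Discrete Subgroups of $Sp(4,\R)$ and $SO(q,2)$}
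\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kadison-Kaplansky conjecture for every torsion-free discrete subgroup of $Sp(4,\R)$, $SU(2,2)$ or $SO_0(q,2)$, $q\ge3$, and in particular for the torsion-free subgroups of $Sp(4,\Z)$. More generally, we show that for any discrete subgroup, and any probability measure preserving action on a compact metrizable space, the range of the trace on the $K$-theory of the reduced crossed product is the one predicted by the Baum-Connes conjecture. Our method is to perturb a projection by a weak random magnetic field, after which the average of its Chern character is absolutely summable.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to carry one of the main consequences of the Connes-Kasparov isomorphism from a semisimple group over to its discrete subgroups, for a family of groups of real rank two.

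The $K$-theory of the reduced $C^*$-algebra of a connected, linear, real reductive group is freely generated by indexes of Dirac operators. Clare, Higson and Song \cite{CHS}, continuing their work with Tang \cite{CHST}, matched each generator with a component of the tempered dual. For a discrete subgroup $\Gamma$ no description of the tempered dual is available, and the assertion that every $K$-theory class is an index is the surjectivity part of the Baum-Connes conjecture \cite{BCH}. When $\Gamma$ is torsion-free, surjectivity implies the \emph{trace conjecture}, that the canonical trace is integer-valued on $K_0(C^*_r(\Gamma))$. This in turn implies the \emph{Kadison-Kaplansky conjecture}, that $C^*_r(\Gamma)$ has no idempotents other than $0$ and $1$. See \cite{Valette} for a recent account. The background to our work is as follows.

\begin{enumerate}[\rm (i)]
\item The two conjectures hold for free groups \cite{PV,Connes85}, for groups with the Haagerup property \cite{HK}, for hyperbolic groups \cite{MY,Puschnigg}, and for uniform lattices with the rapid decay property \cite{Lafforgue02}.

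\item None of these results applies to a non-uniform lattice in a simple group of higher rank, such as $Sp(4,\Z)$. This group has property (T), and its solvable subgroups of exponential growth rule out rapid decay \cite{Jolissaint}. Moreover $Sp(4,\R)$ has strong property (T) \cite{dLdlS}, which obstructs the known approaches to the Baum-Connes conjecture with coefficients \cite{Lafforgue10}.

\item A finitely generated counterexample to the Kadison-Kaplansky conjecture has recently been announced \cite{OpenAI}, so a proof should be expected to depend on the geometry of the group.
\end{enumerate}

Let $G$ be a connected Lie group with finite center that is locally isomorphic to $SO(q,2)$, with $q\ge 3$. The cases $q=3$ and $q=4$ include $Sp(4,\R)$ and $SU(2,2)$. We shall prove the following for every discrete subgroup $\Gamma\subseteq G$.

\begin{enumerate}[\rm (i)]
\setcounter{enumi}{3}
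\item If $\Gamma$ acts on a compact metrizable space $\Omega$, preserving a probability measure, then every class in $K_0(C(\Omega)\rtimes_r\Gamma)$ has the same trace as a class in the image of the Baum-Connes assembly map.

\item If $\Gamma$ is torsion-free, then the trace conjecture and the Kadison-Kaplansky conjecture hold for $\Gamma$.
\end{enumerate}
These are Theorem~\ref{thm-main} and Corollary~\ref{cor-main}. They apply to the principal congruence subgroups of level at least $3$ in $Sp(4,\Z)$, and to the modular groups of integral quadratic forms of signature $(q,2)$. We know of no earlier proof of (v) for a non-uniform lattice in any of these groups. We do not prove that the assembly map is surjective; see Remark~\ref{rem-limits}.

In outline, we shall compare two projections after passing to the crossed product by an amenable action, whose $K$-theory is known. This strategy was used for the complex group algebra by Fuchs \cite{Fuchs}, following ideas of Puschnigg, and it is related to Connes' transverse fundamental class \cite{Connes86}. For the $C^*$-algebra, the difficulty is that the cyclic cochains involved are sums over closed loops in $\Gamma$, and there is no apparent reason for these sums to converge.

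We shall make them converge by introducing a weak random magnetic field. The field does not close a spectral gap, and it changes the trace of a spectral projection only slightly. But averaging over the field all but eliminates the loops that enclose a substantial area (Sections~\ref{sec-cone} and \ref{sec-fields}). The remaining loops retrace themselves, and the Cauchy-Schwarz inequality suffices to estimate them (Section~\ref{sec-summability}). The cochains are constructed in Section~\ref{sec-cyclic}, and the argument is concluded in Section~\ref{sec-trace}.

Several of the ingredients are borrowed. Producing an area law from random vortices is an idea from gauge theory \cite{tHooft}, and our vortices are the totally geodesic cycles of \cite{MR}. The estimate in Section~\ref{sec-summability} descends from Haagerup's inequality \cite{Haagerup}, and the choice of a scale there is a form of coarse differentiation \cite{EFW}. The passage from equivariant forms on loop spaces to cyclic cochains is in the spirit of \cite{GJP}.

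\subsection*{Notes on Terminology}
The groups $G$ and $\Gamma$ will be as above throughout. We fix a maximal compact subgroup $K\subseteq G$, with Cartan decomposition $\mathfrak g_0=\mathfrak k_0\oplus\mathfrak s_0$, and write $X=G/K$ and $o=eK$. The symmetric space $X$ has rank two and even dimension, and we fix an orientation on it. A \emph{flat} will always be a maximal, hence two-dimensional, flat. We shall use the basic convexity properties of CAT(0) spaces \cite{BH} without comment.

When $y\in\Gamma$ appears in a geometric context it stands for the point $y\cdot o\in X$. We fix a constant $D$ such that
\begin{equation}
\label{eq-growth}
\operatorname{vol}B(x,R)\le Ce^{DR}\quad\text{and}\quad \#\{\,y\in\Gamma: d(x,y)\le R\,\}\le Ce^{DR}
\end{equation}
for all $x\in X$ and $R\ge0$. Here and below $C$ denotes a constant that may change from line to line. Operators on $\ell^2(\Gamma,\C^N)$ will be written as matrices with entries $T(y,y')\in M_N(\C)$. An operator has \emph{propagation at most $r$} if $T(y,y')=0$ whenever $d(y,y')>r$.

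\section{Loops in the Asymptotic Cone}
\label{sec-cone}

In this section we shall show that a long loop in $X$, viewed from far away, either winds around a disk in some flat or retraces itself.

Fix a nonprincipal ultrafilter on the positive integers. Limits in $j$, and the phrase \emph{for almost all $j$}, will refer to it. Given integers $k_j\to\infty$, let $Y$ be the ultralimit of the pointed spaces $(X,d/k_j,o)$. It is a complete CAT(0) space.

\begin{definition}
\label{def-null}
A \emph{scaled sequence} is a sequence of piecewise geodesic loops $c_j\colon[0,1]\to X$, based at $o$, with Lipschitz constants $O(k_j)$. Its limit is a Lipschitz loop in $Y$. A Lipschitz loop $\gamma$ in $Y$ is \emph{null} if
\[
\int_\gamma f\,dg:=\int_0^1 (f\circ\gamma)(s)\,(g\circ\gamma)'(s)\,ds=0
\]
for all Lipschitz functions $f,g\colon Y\to\R$.
\end{definition}

An \emph{apartment} in $Y$ is the limit $A$ of a sequence of flats $F_j$ with $d(o,F_j)=O(k_j)$. The nearest point projections $\pi_{F_j}\colon X\to F_j$ converge to a $1$-Lipschitz retraction $\pi_A\colon Y\to A$.

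By a theorem of Kleiner and Leeb \cite[Thm.~5.2.1]{KL}, these apartments make $Y$ into a Euclidean building. We shall use one property of buildings, namely that for every point $z$, every segment is covered by finitely many Weyl chambers based at $z$. This is property (FC$''$) in \cite{Schwer}; see \cite{Parreau} for the comparison of the various definitions of a building. Since Weyl chambers are convex, it has the following consequence.

\begin{lemma}
\label{lem-building}
If $z\in Y$, then every geodesic segment in $Y$ may be divided into finitely many subsegments, each of which lies in an apartment that contains $z$. \qed
\end{lemma}

\begin{proposition}
\label{prop-winding}
If a Lipschitz loop $\gamma$ in $Y$ is not null, then there is an apartment $A$, and a closed disk in $A$ disjoint from $\pi_A\circ\gamma$, around which $\pi_A\circ\gamma$ has nonzero winding number.
\end{proposition}

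The proof depends on a computation in the symmetric space.

\begin{lemma}
\label{lem-area}
If $F$ is a flat, then at any point at distance $t>0$ from $F$ the differential of $\pi_F$ multiplies areas by at most $Ct^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume that the point is $\exp_o(tu)$, where $T_oF=\mathfrak a_0\subseteq\mathfrak s_0$ and $u$ is a unit vector orthogonal to $\mathfrak a_0$. A unit tangent vector at this point is the value $J(t)$ of a Jacobi field with $J(0)=v\in\mathfrak a_0$ and $J'(0)\perp\mathfrak a_0$. Its image under $d\pi_F$ is $v$, and $\|v\|\le1$. Let $S$ be the nonnegative square root of the operator $(\ad u)^2$ on $\mathfrak s_0$. After parallel transport,
\[
J(t)=\cosh(tS)\,v+\frac{\sinh(tS)}{S}\,J'(0).
\]
Therefore
\[
\langle Sv,v\rangle\le\langle S\coth(tS)v,v\rangle=\Bigl\langle J(t),\frac{S}{\sinh(tS)}\,v\Bigr\rangle\le\frac1t .
\]
The form $\langle Sv,v\rangle$ is nonzero on $\mathfrak a_0$, because $\mathfrak a_0$ is maximal abelian, and by compactness its largest eigenvalue is bounded below independently of $u$. So $d\pi_F$ maps the unit ball into the intersection of the unit disk with a strip of width $Ct^{-1/2}$.
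\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-winding}]
Orient each apartment. For a Lipschitz loop $c$, let $w_A(c)$ be the winding number of $\pi_A\circ c$, regarded as an almost everywhere defined function on $A$. It is locally constant off $\pi_A\circ c$. So it suffices to prove that if $w_A(\gamma)=0$ for every $A$, then $\gamma$ is null.

Let $A'$ be a second apartment, and let $Q$ be a closed square in $A'\setminus A$. It is a limit of flat squares $Q_j$ with area $O(k_j^2)$ and with $d(Q_j,F_j)\to\infty$. By Lemma~\ref{lem-area}, the signed area enclosed by $\pi_{F_j}(\partial Q_j)$ is $o(k_j^2)$. Signed area is continuous under uniform convergence of uniformly Lipschitz plane loops, so the Jacobian of $\pi_A|_{A'}$ has integral zero over $Q$. It therefore vanishes almost everywhere on $A'\setminus A$. By the degree formula for Lipschitz maps, if $\Delta$ is an oriented triangle in $A'$, then
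\begin{equation}
\label{eq-triangle}
w_A(\partial\Delta)=\pm 1_{\Delta\cap A}\quad\text{almost everywhere},
\end{equation}
where the sign compares the two orientations of the convex set $\Delta\cap A$.

Now define
\[
\|c\|=\sup\sum_l\int_{E_l}|w_{A_l}(c)|,
\]
the supremum being over finite families of apartments $A_l$ and pairwise disjoint Borel sets $E_l\subseteq A_l$. This quantity is subadditive under addition of cycles, and by Fatou's lemma it is lower semicontinuous under uniform convergence.

Let $P$ be a closed geodesic polygon. By coning from a vertex and using Lemma~\ref{lem-building}, we may write $P=\sum_i\partial\Delta_i$, where the $\Delta_i$ are finitely many oriented triangles in apartments $A_i$, of total area at most $\length(P)^2$. So $\|P\|\le\length(P)^2$ by \eqref{eq-triangle}, and by semicontinuity the same inequality holds for every Lipschitz loop. Next, put $E_l=A_l\setminus\bigcup_{i<l}A_i$. If $f$ and $g$ are $1$-Lipschitz, then by Stokes' theorem and \eqref{eq-triangle},
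\[
\Bigl|\int_Pf\,dg\Bigr|=\Bigl|\sum_{l,i}\int_{\Delta_i\cap E_l}df\wedge dg\Bigr|
=\Bigl|\sum_l\int_{E_l}w_{A_l}(P)\,df\wedge dg\Bigr|\le\|P\|.
\]

Finally, let $P_n$ be the polygon with vertices $\gamma(i/n)$. The cycle $P_n-\gamma$ is a sum of $n$ loops of length $O(1/n)$. So if $\|\gamma\|=0$, then $\|P_n\|=O(1/n)$. The $P_n$ are uniformly Lipschitz and converge uniformly to $\gamma$, and hence $\int_\gamma f\,dg=\lim_n\int_{P_n}f\,dg=0$.
\end{proof}

We turn to the null loops.

\begin{definition}
\label{def-retraced}
Let $c_0,\dots,c_n$ be points of $X$ or of $Y$, and call the segment $[c_{i-1},c_i]$ the $i$'th \emph{edge}. Given a coloring of the edges in red and blue, a \emph{run} is a maximal set of consecutive edges of one color. The sequence is \emph{$(\varepsilon,\ell)$-retraced} if there is a coloring with at most $\varepsilon n$ runs such that, for all but at most $\varepsilon n$ indices $i\ge1$, either
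\begin{enumerate}[\rm (i)]
\item $d(c_{i-1},c_i)<\varepsilon\ell$, or
\item $c_i$ is at distance less than $\varepsilon\ell$ from an edge whose color differs from that of the $i$'th edge.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop-retraced}
If $\gamma$ is a null loop in $Y$ and $\varepsilon>0$, then for all sufficiently large $n$ the sequence $\gamma(0),\gamma(1/n),\dots,\gamma(1)$ is $(\varepsilon,1/n)$-retraced.
\end{proposition}

\begin{proof}
We shall use two theorems of Kirchheim \cite{Kirchheim}. First, for almost every $s\in(0,1)$ there is a number $v(s)\ge0$ such that
\begin{equation}
\label{eq-diff}
d\bigl(\gamma(s+a),\gamma(s+b)\bigr)=v(s)|a-b|+o(|a|+|b|).
\end{equation}
Second, $\int_Ev=\int_Y\#(E\cap\gamma^{-1}(z))\,d\mathcal H^1(z)$ for every measurable set $E$, where $\mathcal H^1$ is Hausdorff measure. Let $S$ be the set where \eqref{eq-diff} holds with $v(s)>0$. The second formula shows that the multiplicity of $\gamma$ is integrable, and hence that
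\begin{equation}
\label{eq-ac}
\bigl|S\cap\gamma^{-1}(\gamma(E))\bigr|\longrightarrow0\quad\text{as}\quad|E|\longrightarrow0 .
\end{equation}
Call $s'$ a \emph{partner} of $s$ if $s'\ne s$ and $\gamma(s')=\gamma(s)$. The same formula shows that for almost every $s\in S$, all the partners of $s$ lie in $S$.

We claim that every $s\in S$ has a partner. If not, put $v=v(s)$ and
\[
f_\delta=\max\bigl\{0,\,v\delta-d(\,\cdot\,,\gamma(s))\bigr\},\qquad g_\delta=d\bigl(\,\cdot\,,\gamma(s-2\delta)\bigr).
\]
For small $\delta$, the function $f_\delta\circ\gamma$ vanishes outside $[s-2\delta,s+2\delta]$. By \eqref{eq-diff}, the uniformly Lipschitz functions $\delta^{-1}f_\delta(\gamma(s+\delta a))$ and $\delta^{-1}g_\delta(\gamma(s+\delta a))$ of $a\in[-2,2]$ converge uniformly to $v\max\{0,1-|a|\}$ and $v(a+2)$. So $\delta^{-2}\int_\gamma f_\delta\,dg_\delta\to v^2$, which is impossible since $\gamma$ is null.

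Color $s$ red if it has no smaller partner, and blue otherwise. This coloring is Borel, and every $s\in S$ has a partner of the other color. By \eqref{eq-ac} we may change the coloring on a set of small measure, so that each color is a finite union of intervals, and so that every $s\in S$ outside a set of measure less than $\varepsilon/2$ has a partner $s'\in S$ of the other color, with both $s$ and $s'$ interior to their colors. Give the $i$'th edge the color of $i/n$. The number of runs is then bounded independently of $n$.

Let $s$ and $s'$ be as above, and let $i=\lceil ns\rceil$. After discarding a null set, we may assume that $s$ is a density point of every set $\gamma^{-1}(\gamma(I))$ that contains it, where $I$ is a closed interval with rational endpoints. Choose such an interval around $s'$ on which $d(\gamma(u),\gamma(s'))\ge\frac12v(s')|u-s'|$. By density there are $u_n\in I$ with
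\[
d\bigl(\gamma(i/n),\gamma(u_n)\bigr)=o(1/n),
\]
and necessarily $u_n-s'=O(1/n)$. Let $i'=\lceil nu_n\rceil$. By \eqref{eq-diff} at $s'$, the sum of the distances from $\gamma(u_n)$ to the endpoints of the $i'$'th edge exceeds the length of that edge by $o(1/n)$. By CAT(0) comparison, $\gamma(u_n)$ is within $o(1/n)$ of that edge. So (ii) holds for the index $i$ when $n$ is large.

If instead \eqref{eq-diff} holds with $v(s)=0$, then (i) holds for $i=\lceil ns\rceil$ when $n$ is large. By dominated convergence, the proportion of indices that satisfy neither condition is eventually less than $\varepsilon$.
\end{proof}

\section{Random Magnetic Fields}
\label{sec-fields}

If $\beta$ is a closed $2$-form on $X$ and $c$ is a Lipschitz loop, then we shall write $\Flux_\beta(c)$ for the integral of $\beta$ over any Lipschitz disk bounded by $c$.

\begin{definition}
\label{def-field}
A \emph{random magnetic field} is a random smooth, closed, real $2$-form $\beta$ on $X$ whose law is $G$-invariant, and whose pointwise norm is bounded by a non-random constant. We shall write
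\[
W_\beta(c)=\EE\,\exp\bigl(i\Flux_\beta(c)\bigr),
\]
where $\EE$ denotes the expected value. The field is \emph{dephasing} if, for every scaled sequence $(c_j)$ whose limit is not null, and for every $M>0$,
\[
|W_\beta(c_j)|\le e^{-Mk_j}\quad\text{for almost all $j$}.
\]
\end{definition}

\begin{theorem}
\label{thm-field}
There is a random magnetic field $\beta$ on $X$ such that $t\beta$ is dephasing for every $t>0$.
\end{theorem}

For the proof we may take $G$ to be the identity component of the orthogonal group of the form
\[
x_1^2+\cdots+x_q^2-\sqrt2\,\bigl(x_{q+1}^2+x_{q+2}^2\bigr),
\]
and $X$ to be the space of negative-definite planes in $\R^{q+2}$. The Galois conjugate form is definite, and so the matrices in $G$ with entries in $\Z[\sqrt2]$ constitute a uniform lattice $\Lambda$ \cite[Sec.~5.5]{Morris}. This lattice has no relation to $\Gamma$.

If $u$ is a vector of positive square, then the planes orthogonal to $u$ form a totally geodesic submanifold $V_u\subseteq X$ of codimension two. We shall call it a \emph{vortex}.

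\begin{lemma}
\label{lem-vortices}
There is a set $\mathcal V$ of vortices, which is a finite union of $\Lambda$-orbits, such that:
\begin{enumerate}[\rm (i)]
\item The number of members of $\mathcal V$ that meet a unit ball in $X$ is uniformly bounded.
\item Every open unit disk in every flat $F$ contains a point at which some member of $\mathcal V$ meets $F$ transversally.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be defined over $\Q(\sqrt2)$. The vectors $\lambda u$, with $\lambda\in\Lambda$, for which $V_{\lambda u}$ meets a given compact set are bounded. So are their Galois conjugates and their denominators, and hence they are finite in number. Since $\Lambda$ is uniform, (i) holds for any finite union of such orbits.

The group $G$ acts transitively on the pairs $(x,F)$ with $x\in F$. Take $x$ to be the span of $e_{q+1}$ and $e_{q+2}$, so that $T_xX=\operatorname{Hom}(x,x^\perp)$, and take $T_xF$ to be spanned by the matrix units $e_{q+1}\mapsto e_1$ and $e_{q+2}\mapsto e_2$. For $u\in x^\perp$ the space $T_xV_u$ consists of the maps with image orthogonal to $u$, so $V_{e_1+e_2}$ is transversal to $F$ at $x$. Transversal intersections persist under small perturbations. So, for every pair $(x,F)$, some vortex defined over $\Q(\sqrt2)$ meets $F$ transversally at distance less than $1$ from $x$, and it does the same for all nearby pairs. The space of pairs is compact modulo $\Lambda$, so finitely many orbits suffice for (ii).
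\end{proof}

\begin{lemma}
\label{lem-decay}
Let $g\Lambda\in G/\Lambda$ be distributed according to the invariant probability measure. There is a constant $a>0$ such that, for all $x,x'\in X$, the probability that some member of $g\mathcal V$ passes within distance $3$ of both $x$ and $x'$ is at most $Ce^{-a\,d(x,x')}$.
\end{lemma}

\begin{proof}
It suffices to treat the orbit of a single vortex $V$, with stabilizer $\Lambda_V$. Let $f_x$ be the characteristic function of $\{\,g\in G/\Lambda_V: d(gV,x)\le3\,\}$. By unfolding, the expected number of members of the translated orbit that pass within distance $3$ of both points is $\int_{G/\Lambda_V} f_xf_{x'}$. In particular $f_o\in L^2(G/\Lambda_V)$, by Lemma~\ref{lem-vortices}, and the expected number is a matrix coefficient of this $K$-invariant vector.

The group $\Lambda_V$ preserves a line, so by the Borel density theorem it is not a lattice, and $L^2(G/\Lambda_V)$ has no nonzero invariant vectors. In any unitary representation of a simple group of higher rank without invariant vectors, the matrix coefficients of $K$-invariant vectors decay exponentially \cite{Cowling,CHH}. The lemma follows.
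\end{proof}

To each vortex $V$, with an orientation of its normal bundle, we attach the Thom form $\beta_V=d(\rho\,\psi)$ \cite[\S6]{BT}. Here $\psi$ is the angular form determined by the normal connection, and $\rho$ is a fixed smooth function of the distance to $V$, equal to $-1$ near $V$ and to $0$ at distance at least $1$. The form $\beta_V$ is closed and is supported in the unit neighborhood of $V$. By homogeneity, it and each of its derivatives are bounded independently of $V$. If a loop avoids the unit neighborhood of $V$, then its flux is the intersection number of $V$ with any disk that the loop bounds.

\begin{proof}[Proof of Theorem~\ref{thm-field}]
Choose $g\Lambda$ at random as above, and then choose independent random variables $\xi_V$, uniformly distributed in $[-1,1]$, for $V\in g\mathcal V$. By Lemma~\ref{lem-vortices},
\[
\beta_1=\sum_{V\in g\mathcal V}\xi_V\beta_V
\]
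is a random magnetic field; its law does not depend on the orientations. With $\sinc(u)=\sin(u)/u$, we have
\begin{equation}
\label{eq-sinc}
W_{t\beta_1}(c)=\EE\prod_{V\in g\mathcal V}\sinc\bigl(t\Flux_{\beta_V}(c)\bigr).
\end{equation}
Let $\beta_1,\beta_2,\dots$ be independent copies of this field, and define $\beta=\sum_i2^{-i}\beta_i$. Then $W_{t\beta}$ is the product of the functions $W_{2^{-i}t\beta_1}$. So, given a scaled sequence whose limit is not null, it suffices to find one constant $a'>0$ such that for every $t>0$,
\begin{equation}
\label{eq-one-copy}
|W_{t\beta_1}(c_j)|\le e^{-a'k_j}\quad\text{for almost all $j$}.
\end{equation}

We shall drop the index $j$; all the constants below are independent of $j$ and $t$. By Proposition~\ref{prop-winding} there are $\delta>0$ and an integer $w\ne0$ such that, for almost all $j$, there is a flat $F$ with $d(o,F)=O(k)$, and a disk $Q\subseteq F$ of radius $\delta k$, around every point of which $\pi_F\circ c$ has winding number $w$. A vortex that meets $F$ transversally meets it in only one point, by convexity. So by Lemma~\ref{lem-vortices} there is $\delta'>0$ such that, for every $g$, at least $2\delta'k^2$ members of $g\mathcal V$ cross $Q$ transversally.

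Let $\Sigma$ be the annulus swept out by the geodesics from $c(s)$ to $\pi_F(c(s))$. Choose $O(k)$ points that are $1$-dense on $c$, and choose points at unit spacing along each of the corresponding geodesics. We obtain a set of $O(k^2)$ points that is $2$-dense in $\Sigma$. Call one of these points \emph{near} if it is within distance $\kappa k$ of $F$, and \emph{far} otherwise. There are at most $Ck(\kappa k+1)$ near points. So we may fix $\kappa>0$ so that, for large $k$, at most $\delta'k^2$ members of $g\mathcal V$ pass within distance $3$ of a near point. By Lemma~\ref{lem-decay}, the probability that some member meets $Q$ and passes within distance $3$ of a far point is at most $Ck^4e^{-a\kappa k}$.

Outside of this event, at least $\delta'k^2$ vortices cross $Q$ transversally and have unit neighborhoods disjoint from $\Sigma$. For each of them,
\[
\Flux_{\beta_V}(c)=\Flux_{\beta_V}(\pi_F\circ c)=\pm w .
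\]
It follows from \eqref{eq-sinc} that
\[
|W_{t\beta_1}(c)|\le Ck^4e^{-a\kappa k}+|\sinc(tw)|^{\delta'k^2}.
\]
Since $|\sinc(tw)|<1$, this gives \eqref{eq-one-copy} with $a'=a\kappa/2$.
\end{proof}

\section{A Summability Theorem}
\label{sec-summability}

Let $\beta$ be a random magnetic field. Choose a primitive $\alpha_\beta$ for it, say the radial primitive based at $o$, and for $y,y'\in\Gamma$ define
\[
u_\beta(y,y')=\exp\Bigl(i\int_{[y,y']}\alpha_\beta\Bigr).
\]
The product of these phases around a closed polygon $c$ is $\exp(i\Flux_\beta(c))$.

\begin{definition}
\label{def-elementary}
Let $r\ge1$. A random operator $T$ on $\ell^2(\Gamma,\C^N)$ is \emph{$r$-elementary} if $\|T\|\le1$ for every value of $\beta$, and if
\[
T(y,y'')=\sum_{y'\in\Gamma}t(y,y',y'')\,u_\beta(y,y')\,u_\beta(y',y''),
\]
where $t$ is a non-random, $M_N(\C)$-valued function with $\|t\|\le r$ that vanishes unless $d(y,y')\le r$ and $d(y',y'')\le r$. No $\Gamma$-invariance is assumed.
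\end{definition}

\begin{theorem}
\label{thm-summability}
Let $\beta$ be dephasing, and let $m$, $N$, $r$ and $\eta>0$ be given. There is a constant $C$ such that if $S_0,\dots,S_m$ are products of $r$-elementary operators, with $k$ factors altogether, then
\[
\sum_{y_1,\dots,y_m\in\Gamma}\Bigl|\,\EE\,\tr\bigl(S_0(e,y_1)S_1(y_1,y_2)\cdots S_m(y_m,e)\bigr)\Bigr|\le Ce^{\eta k}.
\]
\end{theorem}

\begin{remark}
The inequality is obvious for some large $\eta$. Its content is that $\eta$ may be arbitrarily small, and in this respect it will serve as our substitute for rapid decay.
\end{remark}

We shall first estimate a sum over retraced sequences. No randomness is involved here.

\begin{lemma}
\label{lem-count}
Let $0<\varepsilon<1$ and $\ell\ge1$. Let $f_1,\dots,f_n$ be nonnegative functions on $\Gamma\times\Gamma$ that vanish where $d(y,y')>4r\ell$, and suppose that the row and column sums of $f_i^2$ are at most $M_i$, where $M_i\ge1$. Then
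\[
\sum\ \prod_{i=1}^nf_i(c_{i-1},c_i)\le C\,\ell^n\,e^{14Dr\varepsilon n\ell}\prod_{i=1}^nM_i ,
\]
where the sum is over the $(\varepsilon,\ell)$-retraced sequences $c_0,\dots,c_n$ in $\Gamma$ with $c_0=e$, and where $C$ depends only on $n$ and $r$.
\end{lemma}

\begin{proof}
We may restrict to sequences with $d(c_{i-1},c_i)\le4r\ell$ for all $i$. At the cost of a factor depending only on $n$, we may also fix the coloring in Definition~\ref{def-retraced}, the set of exceptional indices, the alternative that holds for each other index, and the edge that appears whenever that alternative is (ii). Since
\[
\prod_if_i\le\frac12\prod_{i\text{ red}}f_i^2+\frac12\prod_{i\text{ blue}}f_i^2 ,
\]
it suffices by symmetry to sum the first product over the sequences that satisfy these fixed conditions.

We shall choose the vertices one at a time, starting with $c_0$. Whenever a vertex of a red run is chosen, we immediately choose all the other vertices of that run, moving outwards in both directions. The sum over each of these is controlled by a row or column sum of the corresponding $f_i^2$. Distinct red runs have no vertex in common, so the total cost of these steps is at most $\prod M_i$.

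Otherwise, let $i$ be the least index for which $c_i$ has not been chosen. The $i$'th edge is necessarily blue. We count the possibilities using \eqref{eq-growth}.
\begin{enumerate}[\rm (a)]
\item If $i$ is exceptional, then there are at most $Ce^{4Dr\ell}$ choices for $c_i$. This occurs at most $\varepsilon n$ times.
\item If (i) holds, then there are at most $Ce^{D\varepsilon\ell}$ choices for $c_i$.
\item If (ii) holds, and if the red edge in question has been chosen, then there are at most $C\ell e^{D\varepsilon\ell}$ choices for $c_i$.
\item If (ii) holds, and if the red edge has not been chosen, then we choose one of its endpoints first. It lies within $9r\ell$ of $c_{i-1}$, so there are at most $Ce^{9Dr\ell}$ choices. This occurs at most once for each run, hence at most $\varepsilon n$ times.
\end{enumerate}
Summing over the vertices in the reverse order gives the lemma.
\end{proof}

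\begin{proof}[Proof of Theorem~\ref{thm-summability}]
We may assume that $k$ is large. Fix $\varepsilon\in(0,1)$ with $26Dr\varepsilon<\eta$.

By a \emph{path} we shall mean a sequence $z=(z_0,\dots,z_{2k})$ in $\Gamma$ with $z_0=z_{2k}=e$ and $d(z_{i-1},z_i)\le r$. We identify it with the piecewise geodesic loop that passes through $z_i$ at time $i/2k$. After expanding the elementary factors, the sum in the theorem takes the form
\begin{equation}
\label{eq-paths}
\sum_z\phi(y_1,\dots,y_m)\,a(z)\,W_\beta(z).
\end{equation}
Here $y_1,\dots,y_m$ are the values of $z$ at $m$ fixed even times, which we shall call the \emph{marked} times, $\phi$ is a function of modulus one, and $a(z)$ is the trace of a product of values of the functions $t$. Since $|a(z)|\le Nr^k$, and since the number of paths is at most exponential in $k$, we may fix $M$ so that $\sum_z|a(z)|\le e^{Mk}$.

If $n$ is a power of $2$, then the \emph{$n$-sample} of $z$ is the sequence $c_i=z_{2\lfloor ik/n\rfloor}$, for $0\le i\le n$. Say that $z$ is \emph{$n$-good} if its $n$-sample is $(\varepsilon,k/n)$-retraced. We claim that there is a finite set $\mathcal N$ of powers of $2$, all at least $m/\varepsilon$, such that when $k$ is large, every path with $|W_\beta(z)|>e^{-Mk}$ is $n$-good for some $n\in\mathcal N$.

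If not, then for every $j$ there is a path with $k_j\ge j$ and $|W_\beta|>e^{-Mk_j}$ that is not $n$-good for any power of $2$ in $[m/\varepsilon,j]$. These paths form a scaled sequence, whose limit $\gamma$ is null because $\beta$ is dephasing. By Proposition~\ref{prop-retraced}, the points $\gamma(i/n)$ are $(\varepsilon,1/n)$-retraced for some power $n\ge m/\varepsilon$ of $2$. The inequalities in Definition~\ref{def-retraced} are strict, and geodesics converge to geodesics, so the $j$'th path is $n$-good for almost all $j$. This contradiction proves the claim.

The paths that are not $n$-good for any $n\in\mathcal N$ therefore contribute at most $1$ to \eqref{eq-paths}. We partition the other paths according to the \emph{least} $n\in\mathcal N$ for which they are $n$-good. The $n$-sample determines all the coarser samples, so membership in the $n$'th class depends only on the $n$-sample. Within that class, we may therefore sum freely over the values of the path at all times that are neither sampled nor marked, inside the expectation. This reassembles the products of the elementary operators. So the contribution of the $n$'th class is at most
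\[
N\cdot\EE\sum\ \prod_{i=1}^nf_i(c_{i-1},c_i),
\]
where the sum is over retraced sequences as in Lemma~\ref{lem-count}, with $\ell=k/n$, and where the $f_i$ are as follows.

There are at most $2\ell$ elementary factors between consecutive sample times, so $f_i$ vanishes where $d>4r\ell$. If no marked time lies strictly inside the $i$'th interval, then $f_i(y,y')=\|S(y,y')\|$ for an operator $S$ of norm at most $1$, and we may take $M_i=N$. If $m_i>0$ marked times lie inside it, then $f_i$ is a sum of at most $R^{m_i}$ terms, each at most $1$, where $R=Ce^{4Dr\ell}$; in this case we may take $M_i=R^{3m_i}$. Since $\sum m_i\le m\le\varepsilon n$, we have $\prod M_i\le Ce^{12Dr\varepsilon k}$. By Lemma~\ref{lem-count}, the contribution of the $n$'th class is at most $Ck^ne^{26Dr\varepsilon k}$. Since $\mathcal N$ is finite, the theorem follows.
\end{proof}

\section{Cyclic Cochains and Step Loops}
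\label{sec-cyclic}

From now on $\Omega$ will be a compact metrizable $\Gamma$-space with an invariant probability measure. For the Kadison-Kaplansky conjecture it is enough to take a point.

\begin{definition}
\label{def-gapped}
A \emph{gapped family} is a family of self-adjoint operators $H=H_{x,s,\omega}$ on $\ell^2(\Gamma,\C^N)$, for $(x,s,\omega)\in X\times[0,1]\times\Omega$, of uniformly bounded propagation, such that:
\begin{enumerate}[\rm (i)]
\item The matrix entries are smooth in $(x,s)$, with all derivatives jointly continuous, and their first derivatives are uniformly bounded.
\item $H_{gx,s,g\omega}(gy,gy')=H_{x,s,\omega}(y,y')$ for all $g\in\Gamma$.
\item $\|1-H^2\|\le1/10$.
\item $H$ is independent of $x$ when $s=0$ and when $s=1$.
\end{enumerate}
\end{definition}

\begin{theorem}
\label{thm-invariance}
Let $H$ be a gapped family, and denote by $P(H)$ the spectral projection of $H$ for $(0,\infty)$. The number
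\[
\int_\Omega\tr\bigl(P(H_{x,s,\omega})(e,e)\bigr)\,d\omega
\]
is the same for $s=0$ as for $s=1$.
\end{theorem}

The proof will occupy the rest of this section.

\subsection*{The magnetic perturbation}
Given a random magnetic field $\beta$, define self-adjoint operators $H^\beta$ by
\[
H^\beta(y,y')=u_\beta(y,y')H(y,y').
\]

\begin{lemma}
\label{lem-gap}
If $t$ is sufficiently small, then $\|1-(H^{t\beta})^2\|\le1/4$ for all $x$, $s$, $\omega$ and all values of $\beta$.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts amenably on the Furstenberg boundary of $G$, so it has property A \cite{HR}, and hence the operator norm localization property \cite{Sako}. That is, for every bound on the propagation there is an $R$ such that $\|T\|\le2\sup_{y}\|T\Pi_y\|$ for all $T$ obeying that bound, where $\Pi_y$ is the projection onto the functions supported in the ball of radius $R$ about $y\in\Gamma$.

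On any ball of a fixed radius, the radial primitive of $t\beta$ based at the center has norm $O(t)$, uniformly. A change of primitive conjugates $H^{t\beta}$ by a diagonal unitary. So $\|(1-(H^{t\beta})^2)\Pi_y\|\le1/10+O(t)$, uniformly in $y$.
\end{proof}

Until the last step of the proof, $\beta$ will be a fixed dephasing field for which $\|1-(H^\beta)^2\|\le1/4$. The symbol $\EE$ will now include integration over $\Omega$.

\subsection*{Differential forms on step loops}
Fix a positive integer $\nu$, to be specified below, and form the vector bundle
\[
E=TX\oplus(TX\otimes\C)^{\oplus\nu}
\]
over $X$, with fiber coordinates $(v_0,v_1,\dots,v_\nu)$ and with the metric and connection $\nabla$ obtained from $X$. Let the circle $\R/\Z$ act on $v_j$ with weight $j$, and let $\iota$ be contraction with the generating vector field. On invariant forms the operator $\mathcal D=d-\iota$ has square zero. We shall say that a smooth form on $E$ is \emph{admissible} if it is invariant under $G$ and under the circle, and is supported in $\{\|v_0\|\le1\}$.

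Let $U_0$ be the pullback to $E$ of a $G$-invariant Thom form for $TX$ that is supported in the unit ball bundle; see \cite[Sec.~1.6]{BGV}. It is admissible and even, and $\mathcal DU_0=0$. We shall localize it by the usual device from equivariant cohomology \cite[Ch.~7]{BGV}. Put
\[
Q=\sum_{j=1}^\nu\|v_j\|^2\quad\text{and}\quad\alpha=\sum_{j=1}^\nu\frac1{2\pi j}\operatorname{Im}\langle\nabla v_j,v_j\rangle .
\]
Then $\mathcal D\alpha=d\alpha-Q$, which is invertible wherever $Q\neq0$. Choose a smooth function $\chi$ that is $0$ near $0$ and $1$ on $[1,\infty)$, and define admissible forms
\begin{equation}
\label{eq-forms}
U_1=\chi(Q)\,\alpha\wedge(\mathcal D\alpha)^{-1}\wedge U_0\quad\text{and}\quad U_2=U_0-\mathcal DU_1 .
\end{equation}
The form $U_2$ is even, it satisfies $\mathcal DU_2=0$, and it is supported in $\{\|v_0\|\le1,\ Q\le1\}$. The norms of all three forms grow at most polynomially along the fibers.

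Next, let
\[
C_m=\{\,\theta_0\le\theta_1\le\dots\le\theta_m\le\theta_0+1\,\}/\Z ,
\]
and let $\Delta^m\subseteq C_m$ be the simplex on which $\theta_0=0$. We orient these by $d\theta_0\cdots d\theta_m$ and $d\theta_1\cdots d\theta_m$. A point of $C_m$ and a tuple $y=(y_0,\dots,y_m)\in\Gamma^{m+1}$ determine a \emph{step loop} $y(\theta)$, which takes the value $y_i$ between $\theta_i$ and $\theta_{i+1}$, where $\theta_{m+1}=\theta_0+1$. Its \emph{length} is
\[
L(y)=d(y_0,y_1)+\dots+d(y_m,y_0).
\]
Writing $\log_x$ for the inverse of the exponential map at $x$, we define a smooth, circle-equivariant map $C_m\times X\to E$ by
\[
v_j=\int_{\R/\Z}e^{2\pi ij\theta}\log_xy(\theta)\,d\theta .
\]
We shall denote by $U^y$ the pullback of an admissible form $U$ along this map.

\begin{lemma}
\label{lem-support}
\begin{enumerate}[\rm (i)]
\item Over each point of $C_m$, the form $U^y$ is supported in a unit ball in $X$, all of whose points are within $L(y)+1$ of every $y_i$.
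\item For each $m$, the norms of $U_1^y$ and $U_2^y$ are bounded by a polynomial in $L(y)$.
\item On the support of $U_2^y$ one has $\min_id(x,y_i)\le2+L(y)/\sqrt\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $-v_0$ is the gradient of the function $\frac12\int d(x,y(\theta))^2\,d\theta$, whose Hessian is at least $1$. So if $\|v_0\|\le1$, then $x$ is within distance $1$ of the minimum point, which lies in the closed convex hull of the $y_i$. This proves (i). Since the curvature is bounded, the covariant derivative of $x\mapsto\log_xy_i$ is at most $C(1+d(x,y_i))$. So on the supports, the $v_j$ and their first derivatives are at most $C(1+L(y))$, which proves (ii).

The map $\log_x$ is $1$-Lipschitz, so the function $\theta\mapsto\log_xy(\theta)$ has total variation at most $L(y)$, and its $j$'th Fourier coefficient is at most $L(y)/2\pi|j|$ for $j\ne 0$. On the support of $U_2^y$, Parseval's identity now gives
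\[
\min_id(x,y_i)^2\le\int_{\R/\Z}\|\log_xy(\theta)\|^2\,d\theta\le3+L(y)^2/\nu .
\qedhere
\]
\end{proof}

\subsection*{The cochains}
We shall use the normalized $(b,B)$-complex of the polynomial algebra $\C[z]$. So a cochain is a finite sequence of multilinear functionals $\varphi(f_0,\dots,f_m)$ that vanish if $f_i=1$ for some $i\ge1$, and
\[
\begin{aligned}
b\varphi(f_0,\dots,f_m)&=\sum_{i=0}^{m-1}(-1)^i\varphi(\dots,f_if_{i+1},\dots)+(-1)^m\varphi(f_mf_0,\dots,f_{m-1}),\\
B\varphi(f_0,\dots,f_m)&=\sum_{i=0}^m(-1)^{mi}\varphi(1,f_i,\dots,f_m,f_0,\dots,f_{i-1}).
\end{aligned}
\]
Given polynomials $f_0,\dots,f_m$, define even, operator-valued forms on the space $C_m\times X\times[0,1]$ by
\[
F_i=f_i(H^\beta)+d\theta_i\wedge d\bigl(f_i(H^\beta)\bigr).
\]
They are circle-invariant and satisfy $\mathcal DF_i=0$. The same is therefore true of the scalar forms
\[
T^y=\EE\,\tr\bigl(F_0(y_m,y_0)F_1(y_0,y_1)\cdots F_m(y_{m-1},y_m)\bigr).
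\]
The field enters here only through fluxes of closed polygons, and the law of $(\beta,\omega)$ is invariant. So $T^{gy}$ is the translate of $T^y$ by $g\in\Gamma$, just as $U^{gy}$ is the translate of $U^y$. For an admissible form $U$, and for $s=0,1$, we may therefore define
\[
\begin{aligned}
\varphi^s_U(f_0,\dots,f_m)&=\sum_{y\in\Gamma\backslash\Gamma^{m+1}}\int_{\Delta^m\times X\times\{s\}}U^y\wedge T^y,\\
\psi_U(f_0,\dots,f_m)&=\sum_{y\in\Gamma\backslash\Gamma^{m+1}}\int_{\Delta^m\times X\times[0,1]}U^y\wedge T^y .
\end{aligned}
\]
The sums are finite and the integrands are compactly supported. If $f_i=1$ for some $i\ge1$, then only tuples with $y_{i-1}=y_i$ contribute, the integrand does not involve $\theta_i$, and the integral is zero. The degree of $U^y\wedge T^y$ is bounded independently of $m$, so only finitely many components are nonzero. Thus $\varphi_U^s$ and $\psi_U$ are cochains.

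\begin{lemma}
\label{lem-stokes}
If $U$ is admissible, then $(b+B)\varphi^s_U=-\varphi^s_{\mathcal DU}$. If in addition $U$ is even and $\mathcal DU=0$, then $(b+B)\psi_U=\varphi_U^1-\varphi_U^0$.
\end{lemma}

\begin{proof}
Let $M$ be $X\times\{s\}$ or $X\times[0,1]$, let $\varphi$ be the corresponding cochain, and put $Z^y=U^y\wedge T^y$. We shall integrate the identity
\[
dZ^y-\iota Z^y=(\mathcal DU)^y\wedge T^y
\]
over $\Delta^m\times M$ and sum over $y$.

The face $\theta_i=\theta_{i+1}$ occurs in $\partial\Delta^m$ with sign $(-1)^{i+1}$. On it the form $U^y$ does not depend on $y_i$, and the sum over $y_i$ produces the operator $F_iF_{i+1}$, or $F_mF_0$ if $i=m$. By the Leibniz rule, this is the form associated to the product of the two polynomials. So by Stokes' theorem,
\[
\sum_y\int_{\Delta^m\times M}dZ^y=-b\varphi(f_0,\dots,f_m)+(-1)^m\sum_y\int_{\Delta^m\times\partial M}Z^y .
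\]

By circle-invariance, $\int_{\Delta^m\times M}\iota Z^y=\int_{C_m\times M}Z^y$. Cut $C_m$ into $m+1$ simplices, according to which $\theta_i$ is the first to follow $0\in\R/\Z$. The $i$'th piece is identified with $\Delta^{m+1}$ by a cyclic permutation of the coordinates, of sign $(-1)^{mi}$, and under this identification the integrand is the one that defines $\varphi(1,f_i,\dots,f_{i-1})$. Hence
\[
\sum_y\int_{\Delta^m\times M}\iota Z^y=B\varphi(f_0,\dots,f_m).
\]
Both formulas follow, since $\dim X$ is even, and since $\varphi_U^s$ has only even components when $U$ is even.
\end{proof}

When $s=0$ or $s=1$, the restriction of $T^y$ to $\Delta^m\times X\times\{s\}$ is a constant function. Since $U_0$ has degree $\dim X$, the cochain $\varphi^s_{U_0}$ is concentrated in degree $m=0$. The vector field $x\mapsto\log_xy_0$ has a single zero, of index $1$, and so $\varphi^s_{U_0}$ is the trace
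\[
\tau^s(f)=\EE\,\tr\bigl(f(H^\beta_s)(e,e)\bigr).
\]
It now follows from \eqref{eq-forms} and Lemma~\ref{lem-stokes} that
\begin{equation}
\label{eq-coboundary}
\tau^1-\tau^0=(b+B)\bigl(\psi_{U_2}-\varphi^1_{U_1}+\varphi^0_{U_1}\bigr).
\end{equation}

\subsection*{Continuity}
Let $\mathcal A$ be the completion of $\C[z]$ in the norm
\[
\Bigl\|\sum_k(a_k+b_kz)(1-z^2)^k\Bigr\|=\sum_k\bigl(|a_k|+|b_k|\bigr)2^{-k}.
\]
Multiplication is continuous in this norm, and $\mathcal A$ contains the idempotent
\begin{equation}
\label{eq-P}
P=\frac12+\frac z2\sum_{k=0}^\infty\binom{2k}{k}4^{-k}(1-z^2)^k .
\end{equation}
The value of $P$ on any self-adjoint operator $S$ with $\|1-S^2\|\le1/2$ is the spectral projection of $S$ for $(0,\infty)$.

\begin{proposition}
\label{prop-continuity}
If $\nu$ is sufficiently large, then $\varphi^0_{U_1}$, $\varphi^1_{U_1}$ and $\psi_{U_2}$ extend to continuous cochains on $\mathcal A$.
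\end{proposition}

\begin{proof}
Fix $m$, let each $f_i$ be $(1-z^2)^{k_i}$ or $z(1-z^2)^{k_i}$, and put $k=\sum k_i$. We must bound the values of the cochains by $C2^{-k}$.

There is an $r$, depending only on $H$, such that for every fixed $(x,s,\omega)$ the operators $4(1-(H^\beta)^2)$ and $\frac12H^\beta$ are $r$-elementary, as are a fixed small multiple of their derivatives along unit vectors in $X\times[0,1]$. By the Leibniz rule, each coefficient of $T^y$ in an orthonormal frame is the integral over $\Omega$ of a sum of at most $C(k+1)^{m+1}$ terms. Each term is a scalar of size at most $C4^{-k}$ times an expression of the kind in Theorem~\ref{thm-summability}, with at most $k+m+1$ elementary factors. We apply the theorem with $e^\eta<4/3$, after a cyclic permutation of the factors, and obtain
\begin{equation}
\label{eq-T}
\sum_{y\,:\,y_i=e}\|T^y(x,s)\|\le C3^{-k}
\end{equation}
for every $i$, uniformly in $(x,s)$. In addition $T^y=0$ unless $L(y)\le2r(k+m+1)$.

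In the case of $\varphi^s_{U_1}$ the function $T^y$ is constant. By parts (i) and (ii) of Lemma~\ref{lem-support}, the integral of $U_1^y$ is bounded by a polynomial in $k$. So the required estimate follows from \eqref{eq-T}.

In the case of $\psi_{U_2}$ the form $T^y$ depends on $x$, and we shall use part (iii) of the lemma. It shows that the integrand is supported in the union of the balls $B(y_i,R)$, where $R=2+2r(k+m+1)/\sqrt\nu$. To estimate the integral over the $i$'th ball, represent each $\Gamma$-orbit by the tuple with $y_i=e$, and sum over $y$ before integrating over $x\in B(o,R)$. By \eqref{eq-growth} and \eqref{eq-T},
\[
|\psi_{U_2}(f_0,\dots,f_m)|\le C(k+1)^C\,e^{2Drk/\sqrt\nu}\,3^{-k}.
\]
So it suffices to choose $\nu$ with $e^{2Dr/\sqrt\nu}<3/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-invariance}]
By Proposition~\ref{prop-continuity}, the identity \eqref{eq-coboundary} holds on $\mathcal A$. The Chern character
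\[
\operatorname{ch}(P)=P+\sum_{l\ge1}(-1)^l\frac{(2l)!}{l!}\bigl(P-\tfrac12\bigr)\otimes P^{\otimes2l}
\]
is a cycle in the normalized $(b,B)$-complex \cite{GS}, so it pairs to zero with the coboundary of any cochain that has finitely many components. Therefore $\tau^1(P)=\tau^0(P)$.

Now let $\beta$ be the field provided by Theorem~\ref{thm-field}. By Lemma~\ref{lem-gap}, the above applies to $t\beta$ for every small $t>0$, and so
\[
\EE\,\tr\bigl(P(H_0^{t\beta})(e,e)\bigr)=\EE\,\tr\bigl(P(H_1^{t\beta})(e,e)\bigr).
\]
On both sides the series \eqref{eq-P} converges uniformly in $t$. Each of its terms is a finite sum over closed paths $c$, in which $t$ appears only through the factors $W_{t\beta}(c)$, and these tend to $1$ as $t\to0$. The theorem follows.
\end{proof}

\section{The Range of the Trace}
\label{sec-trace}

The invariant measure on $\Omega$ determines a trace
\[
\tau\Bigl(\sum_gf_g\,g\Bigr)=\int_\Omega f_e(\omega)\,d\omega
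\]
on $C(\Omega)\rtimes_r\Gamma$, and hence a homomorphism $\tau_*$ from $K_0(C(\Omega)\rtimes_r\Gamma)$ to $\R$. We shall denote the Baum-Connes assembly map \cite{BCH} by
\[
\mu\colon K_0^{\mathrm{top}}(\Gamma,C(\Omega))\longrightarrow K_0(C(\Omega)\rtimes_r\Gamma).
\]

\begin{theorem}
\label{thm-main}
Let $G$ be a connected Lie group with finite center that is locally isomorphic to $SO(q,2)$, with $q\ge3$, and let $\Gamma$ be a discrete subgroup of $G$. For every compact metrizable $\Gamma$-space $\Omega$, and every invariant probability measure on $\Omega$,
\[
\tau_*\bigl(K_0(C(\Omega)\rtimes_r\Gamma)\bigr)=\tau_*\bigl(\operatorname{Image}(\mu)\bigr).
\]
\end{theorem}

\begin{proof}
Let $Z$ be the compact convex space of probability measures on the Furstenberg boundary of $G$. Following Higson \cite{Higson}, we consider the homomorphism
\[
j\colon K_0(C(\Omega)\rtimes_r\Gamma)\longrightarrow K_0(C(\Omega\times Z)\rtimes_r\Gamma).
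\]
The space $Z$ is equivariantly contractible for every finite subgroup of $\Gamma$, and so the corresponding map on the groups $K_0^{\mathrm{top}}$ is an isomorphism \cite{Higson,CEO}. The action of $\Gamma$ on $Z$, and hence on $\Omega\times Z$, is amenable \cite{Higson}, and so by Tu's theorem \cite{Tu} the assembly map for $C(\Omega\times Z)$ is an isomorphism. It follows that $j\circ\mu$ is an isomorphism, and that
\[
K_0(C(\Omega)\rtimes_r\Gamma)=\operatorname{Image}(\mu)\oplus\operatorname{Kernel}(j).
\]
We shall show that $\tau_*$ vanishes on the second summand.

A class in the kernel of $j$ may be written as $[p_1]-[p_0]$, where $p_0$ and $p_1$ are projections in $M_N(C(\Omega)\rtimes_r\Gamma)$ that are joined by a path of projections $p_s$ in $M_N(C(\Omega\times Z)\rtimes_r\Gamma)$. Let $\mathcal C$ be the algebra generated by $C(\Omega)$ and the functions $\zeta\mapsto\int f\,d\zeta$ on $Z$, where $f$ is continuous on the boundary. It is a dense, $\Gamma$-invariant $*$-subalgebra of $C(\Omega\times Z)$. Approximate $2p_s-1$, at the points of a fine partition of $[0,1]$, by self-adjoint matrices over the algebraic crossed product of $\mathcal C$, and interpolate using a smooth partition of unity. We obtain self-adjoint elements
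\[
h_s=\sum_gh_{s,g}\,g ,
\]
supported in a fixed finite subset of $\Gamma$, with $\|h_s-(2p_s-1)\|\le1/30$. We may arrange that $h_0$ and $h_1$ do not depend on the variable in $Z$.

For $x\in X$, let $\zeta_x\in Z$ be the unique probability measure that is invariant under the stabilizer of $x$ in $G$. The map $x\mapsto\zeta_x$ is $G$-equivariant. The Poisson transform $x\mapsto\int f\,d\zeta_x$ is smooth, and by homogeneity its gradient is bounded by $C\|f\|_\infty$. The image of $h_s$ in the regular representation associated to the point $(\omega,\zeta_x)$ is the operator
\[
H_{x,s,\omega}(y,y')=h_{s,\,y^{-1}y'}\bigl(y^{-1}\omega,\zeta_{y^{-1}x}\bigr),
\]
and so these operators constitute a gapped family. Theorem~\ref{thm-invariance} asserts that $\tau(P(h_0))=\tau(P(h_1))$. The segment from $h_s$ to $2p_s-1$ consists of invertible self-adjoint elements, so $P(h_s)$ is homotopic to $p_s$ for $s=0,1$. Therefore $\tau_*([p_1]-[p_0])=0$.
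\end{proof}

\begin{corollary}
\label{cor-main}
Let $\Gamma$ be as in Theorem~\textup{\ref{thm-main}}, and let $\tau$ be the canonical trace on $C^*_r(\Gamma)$.
\begin{enumerate}[\rm (i)]
\item If $\Gamma$ is torsion-free, then $\tau_*(K_0(C^*_r(\Gamma)))=\Z$. The only idempotents in $C^*_r(\Gamma)$ are $0$ and $1$, and every element of $C^*_r(\Gamma)$ has connected spectrum.
\item In general, $\tau_*(K_0(C^*_r(\Gamma)))$ lies in the subring of $\Q$ generated by the reciprocals of the orders of the finite subgroups of $\Gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\Omega$ to be a point. On the image of the assembly map, the assertion about $\tau_*$ in (i) is a consequence of Atiyah's $L^2$-index theorem \cite{Atiyah} (see \cite[Sec.~4.1]{Valette}), and the assertion in (ii) is a theorem of L\"uck \cite{Luck}. So both follow from Theorem~\ref{thm-main}.

Every idempotent in $C^*_r(\Gamma)$ is similar to a projection. In case (i) this projection has trace $0$ or $1$, and since the trace is faithful it is $0$ or $1$. An element with disconnected spectrum would yield a nontrivial idempotent by the holomorphic functional calculus.
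\end{proof}

\begin{remark}
\label{rem-limits}
The Baum-Connes conjecture predicts that the kernel of $j$ is zero, whereas we have proved only that the traces $\tau_*$ vanish on it. The constants in Theorem~\ref{thm-summability} are not controlled as the field tends to zero, and our passage to the limit is possible because the trace is a number that varies continuously. The method also appears to be tied to low rank. A random magnetic field defines a degree two cohomology class of $G$ with coefficients in a unitary representation, and such classes vanish for most simple groups of higher rank \cite{VZ}. We therefore do not expect Theorem~\ref{thm-field} to extend to all of them.
\end{remark}

\end{document}
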